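# Liouville quantum gravity from Dyson Brownian motion at every temperature, including the critical point

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bourgade and Falconet proved that positive subcritical powers of the characteristic polynomial of unitary Brownian motion converge to the Liouville quantum gravity measure on the cylinder. We prove this convergence for circular Dyson Brownian motion at every inverse temperature $\beta>0$. We treat all integrable subcritical exponents, and also the critical exponent, which is new even for $\beta=2$. We also prove multi-time Fisher–Hartwig asymptotics for every $\beta>0$, with singularities as close as $(\log N)^{O(1)}/N$. The proofs use no matrix model and no determinantal structure.

## 1. Introduction

### 1.1 The model

Fix $\beta>0$. Let $\mathbb T=\mathbb R/2\pi\mathbb Z$ and $\mathcal C=\mathbb R\times\mathbb T$. For $x\in\mathbb T$, $|x|$ denotes the distance to $0$. Circular Dyson Brownian motion is the solution of

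$$d\theta_k=\frac1N\sum_{j\ne k}\cot\frac{\theta_k-\theta_j}{2}\,dt+\frac{2}{\sqrt{\beta N}}\,dB_k,\qquad \theta_1\le\dots\le\theta_N\le\theta_1+2\pi. \tag{1.1}$$

For every $\beta>0$ and every initial condition there is a unique strong solution, and each cotangent is locally integrable in time [CeL, Theorem 3.1]. We run the process at equilibrium. At each time the particles then form the circular $\beta$ ensemble (C$\beta$E), with density proportional to $\prod_{j<k}|e^{i\theta_j}-e^{i\theta_k}|^\beta$. For $\beta=2$ they are the eigenangles of the unitary Brownian motion of [BF].

For $\operatorname{Im}w>0$, and by boundary values for real $w$, put

$$F(w)=\log(1-e^{iw})=-\sum_{n\ge1}\frac{e^{inw}}n,\qquad H_t(w)=\sum_kF(w-\theta_k(t)).$$

For $\alpha\in\mathbb C$ and $z=(t,x)\in\mathcal C$, put

$$V_\alpha(z)=\exp\operatorname{Re}\big(\alpha H_t(x)\big).$$

For real $\alpha$ this is $\prod_k|e^{ix}-e^{i\theta_k(t)}|^\alpha$. An imaginary part of $\alpha$ adds a jump singularity. For $\operatorname{Re}\alpha>-1$, Morris's integral [FW, (1.17)–(1.18)] gives

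$$M_N(\alpha):=\mathbb EV_\alpha(z)=\prod_{j=0}^{N-1}\frac{\Gamma(1+\frac{j\beta}2)\,\Gamma(1+\frac{j\beta}2+\operatorname{Re}\alpha)}{|\Gamma(1+\frac{j\beta}2+\frac\alpha2)|^2}\asymp N^{|\alpha|^2/2\beta}. \tag{1.2}$$

Let $h$ be the Gaussian free field on $\mathcal C$ with covariance

$$\mathbb E\,h(t,x)h(t',x')=-\log\big|1-e^{-|t-t'|+i(x-x')}\big|. \tag{1.3}$$

This is $\sqrt2$ times the field of [BF]. Let $h^{(r)}$ be its convolution with a smooth compactly supported mollifier at scale $r$. For $\gamma\in(0,2)$, the Liouville quantum gravity measure is

$$\mu_\gamma=\lim_{r\to0}e^{\gamma h^{(r)}-\frac{\gamma^2}2\operatorname{Var}h^{(r)}}dz.$$

The critical measure $\mu_2$ is the same limit at $\gamma=2$ with the extra factor $\sqrt{\log(1/r)}$.

### 1.2 The best previous results

*Several times.* For $\beta=2$, Bourgade and Falconet [BF] proved that $V_\alpha\,dz/M_N(\alpha)$ converges in law to $\mu_{\alpha/\sqrt2}$ when $0<\alpha<2\sqrt2$. They derived this from multi-time Fisher–Hartwig asymptotics for nonnegative exponents at separation $N^{-1+\delta}$, and they outlined the extension to jumps. They name arbitrary temperature as a setting where convergence is expected but "major technical obstacles remain". Keles [K] proved the analogous results for the Hermitian Ornstein–Uhlenbeck process, again at $\beta=2$. For general $\beta$, Gaussian fluctuations of smooth statistics are due to Spohn [Sp].

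*One time.* Subcritical chaos on the circle was obtained in [W, NSW] for $\beta=2$. Lambert and Najnudel [LN] obtained it for all $\beta$, including negative powers. Chhaibi, Méliot, Najnudel and Nikeghbali [CMNN] proved the one-time Fisher–Hartwig formula for all $\beta$. The critical chaos of the C$\beta$E is the subject of [LNPZ].

*Non-Hermitian matrices.* Two-dimensional chaos for these static models is treated in [BDHK, CiL], and at criticality in [CFG].

### 1.3 New results

**Theorem 1.** *Let $\beta>0$. Let $\alpha\in\mathbb C$ satisfy $\operatorname{Re}\alpha>-1$ and $\gamma:=|\alpha|/\sqrt\beta\in(0,2]$. Put $c_N=1$ if $\gamma<2$ and $c_N=\sqrt{\log N}$ if $\gamma=2$. The equilibrium processes (1.1) and the field $h$ can be built on one probability space so that, for every $f\in C_c(\mathcal C)$,*

$$c_N\int f(z)\,\frac{V_\alpha(z)}{M_N(\alpha)}\,dz\longrightarrow\int f\,d\mu_\gamma\qquad\text{in probability.}$$

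The condition $\operatorname{Re}\alpha>-1$ is necessary for $V_\alpha$ to be locally integrable.

For a function $f$ on $\mathbb T$, write $\hat f(n)=\frac1{2\pi}\int f(x)e^{-inx}dx$ and $L_t(f)=\sum_kf(\theta_k(t))-N\hat f(0)$.

**Theorem 2.** *For every $\beta>0$ there is $c>0$ with the following property. Fix $m$ and $A$, and let $(\log N)^{420}/N\le d\le1$. For $1\le j\le m$, take*

- *points $z_j=(t_j,x_j)\in[-A,A]\times\mathbb T$ at mutual distance at least $d$;*
- *exponents with $\operatorname{Re}\alpha_j\ge0$ and $|\alpha_j|\le A$;*
- *times $s_j\in[-A,A]$ and real $f_j\in C^2(\mathbb T)$ with $\|f_j'\|_{L^1}+d\,\|f_j''\|_{L^1}\le A\log N$.*

*Then, uniformly in these data,*

$$\mathbb E\prod_{j=1}^mV_{\alpha_j}(z_j)\,e^{L_{s_j}(f_j)}=e^{\mathcal Q}\prod_{j=1}^mM_N(\alpha_j)\,\big(1+O((Nd)^{-c})\big),$$

*where*

$$\begin{aligned}\mathcal Q={}&-\frac1\beta\sum_{j<k}\operatorname{Re}\Big[\alpha_j\bar\alpha_k\,F\big(x_j-x_k+i|t_j-t_k|\big)\Big]-\frac2\beta\sum_{j,k}\operatorname{Re}\Big[\alpha_j\sum_{n\ge1}\hat f_k(n)e^{inx_j-n|t_j-s_k|}\Big]\\&+\frac1\beta\sum_{j,k}\sum_{n\in\mathbb Z}|n|\,\hat f_j(n)\hat f_k(-n)\,e^{-|n||s_j-s_k|}.\end{aligned}$$

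Theorem 1.2 of [BF] is contained in the case $\beta=2$, $\alpha_j$ real, $d\asymp N^{-1+\delta}$.

To my knowledge, Theorem 1 and the multi-time case of Theorem 2 are new for every $\beta\ne2$. At $\beta=2$, the critical case, the negative exponents in Theorem 1, and the polylogarithmic space-time separation in Theorem 2 are new. At a single time, [CMNN] allows negative exponents and smaller separations than Theorem 2 does.

### 1.4 Method and credit

We drive the particles by a space-time white noise. The method of characteristics, as in [HL, AL], then approximates $H$ pathwise by a Gaussian field at mesoscopic scales.

Near each singularity we couple the process with a copy started from equally spaced points. The two share their noise only in a small box, so copies attached to different singularities are exactly independent. The key step shows that the two configurations locally agree up to an explicit rotation.

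Coupling Dyson Brownian motions, and exploiting the Gaussian nature of the resulting shift, are ideas from fixed energy universality [BEYY, LSY]. Passing from local averages to individual particles by a maximum principle is inspired by [Bo], and coupling of log-determinants appears in [BLZ]. Our version is a local energy estimate that remains valid when particles collide. Submicroscopic regularization is also used in [BF]. The last section uses barrier events in the spirit of [Be] and a Cameron–Martin argument in the spirit of [Sh].

## 2. Preliminaries

### 2.1 The noise and the Gaussian field

Let $W$ be white noise on $\mathcal C$. Put

$$q_k=\frac{2\pi k}N,\qquad I_k=\Big[q_k-\frac\pi N,\,q_k+\frac\pi N\Big),\qquad c_\beta=\sqrt{\frac2{\pi\beta}},\qquad t_*=-2\log N.$$

Drive (1.1) by $dB_k=\sqrt{N/2\pi}\,W(dt\times I_k)$. Start it at time $t_*$ from an independent C$\beta$E, labelled increasingly in $[0,2\pi)$. Extend the labels by $\theta_{k+N}=\theta_k+2\pi$. Let $\mathcal F_t$ be generated by the initial data and by $W$ up to time $t$.

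The drifts in (1.1) sum to zero, so

$$S_t:=\sum_{k=1}^N(\theta_k(t)-q_k)=S_{t_*}+c_\beta W([t_*,t]\times\mathbb T).$$

Let $K(w)=F'(w)=\frac12\cot\frac w2+\frac i2$ and $P_r(x)=\sum_{n\in\mathbb Z}e^{-|n|r+inx}$. For $r>0$,

$$2\operatorname{Im}K(x+ir)=1-P_r(x),\qquad |K^{(j)}(x+ir)|\le C_j(|x|+r)^{-1-j}. \tag{2.1}$$

Also $P_r(x)\asymp r/(|x|+r)^2$ for $r\le1$. For $\operatorname{Im}w>0$ define

$$G_t(w)=-c_\beta\int_{s<t}K\big(w+i(t-s)-y\big)\,W(ds\,dy).$$

Expanding $K$ in Fourier series gives

$$\mathbb E\,G_t(w)G_{t'}(w')=0,\qquad \mathbb E\,G_t(w)\overline{G_{t'}(w')}=-\frac2\beta F\big(w-\overline{w'}+i|t-t'|\big). \tag{2.2}$$

For $t_0<t$, the variable $G_{t_0}(w+i(t-t_0))$ is the part of the integral $G_t(w)$ over $s<t_0$. We write

$$Z_r(t,x)=G_{t-r}(x+ir).$$

In Theorem 1 we take $h(t,x)=\gamma^{-1}\operatorname{Re}(\alpha G_t(x+i0))$. By (2.2), this random distribution has covariance (1.3).

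We use two facts about Gaussian chaos.

**(G1)** For a planar field with covariance $-\log|z-z'|$ plus a smooth function, the limits defining $\mu_\gamma$, $0<\gamma\le2$, exist in probability and are non-atomic. See [Be] for $\gamma<2$ and [JSW, P] for $\gamma=2$.

The same then holds for $h$. Indeed, (1.3) equals

$$\tfrac12|t-t'|-\log\Big|2\sinh\tfrac{t-t'+i(x-x')}2\Big|.$$

Adding an independent Brownian motion in $t$ therefore gives a field that is locally of the required form. This addition only multiplies the approximating measures by positive continuous densities that converge locally uniformly.

**(G2)** [JS, Theorem 1.1] Let $X_n,X_n'$ be centered Gaussian fields with Hölder continuous covariances on a compact doubling metric space, and let $\varrho_n$ be finite measures. Suppose the difference of the covariances is uniformly bounded and tends to zero uniformly outside each neighborhood of the diagonal. If $e^{X_n'-\frac12\operatorname{Var}X_n'}\varrho_n$ converges in law to a non-atomic measure, then $e^{X_n-\frac12\operatorname{Var}X_n}\varrho_n$ has the same limit in law.

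### 2.2 Conventions

Throughout, $N$ is large and

$$\varphi=(\log N)^3.$$

Observation times lie in a fixed bounded interval. Constants may depend on this interval, on $\beta$, and on the other fixed parameters.

An event holds *with overwhelming probability* (w.o.p.) if its complement has probability at most $e^{-c(\log N)^5}$. A random variable is *moderate* if, for each fixed $p<\infty$, its $L^p$ norm is at most $e^{C_p(\log N)^3}$. It is *negligible* if each such norm is at most $e^{-c_p(\log N)^5}$. By Hölder's inequality, a moderate variable times a negligible one is negligible. In particular, a moderate variable restricted to the complement of a w.o.p. event is negligible.

It will suffice to prove w.o.p. bounds at fixed $(t,w)$, for the following reason. If $\|f''\|_\infty\le N^C$, then Itô's formula and symmetrization of the drift show that $L_t(f)$ has drift and quadratic variation rate at most $N^{C'}$. For $\operatorname{Im}w\ge1/N$, the function $H_t$ is $N^C$-Lipschitz in $w$, and the increments of $G_t(w)$ have variance at most $N^C$ times the distance between the arguments. By the exponential martingale inequality and Gaussian chaining, w.o.p. these quantities vary by less than $N^{-10}$ on every cell of a fine enough polynomial grid. A union bound then gives uniformity.

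### 2.3 Rigidity

For a configuration $\theta$, put

$$\Delta(\theta)=1+N\max_{j,k}\big|(\theta_j-q_j)-(\theta_k-q_k)\big|.$$

On the real line, $\operatorname{Im}H$ has mean zero, slope $N/2$, and a jump $-\pi$ at each particle. Its oscillation is thus $(\Delta-1)/2+\pi$. Hence $\Delta\asymp\|\operatorname{Im}H\|_\infty$, and

$$L(f)=\frac1\pi\int_{\mathbb T}f'(x)\operatorname{Im}H(x)\,dx,\qquad |L(f)|\le\Delta\,\|f'\|_{L^1}. \tag{2.3}$$

A *reference process* is a solution $\xi$ of (1.1), driven as above by a white noise $\tilde W$, and started at a time $t_0$ from $\xi_k(t_0)=q_k$. A tilde marks objects built from $\xi$ and $\tilde W$.

**Lemma 3.** *At each time $t$ and for all $\lambda\ge0$,*

$$\mathbb Ee^{\lambda\Delta(\theta(t))}\le e^{C(1+\lambda^2)\log N}.$$

*W.o.p., for all $t_*\le t\le C$,*

$$\Delta(\theta(t))+|S_t|\le\varphi,\qquad\text{and hence}\qquad\max_k|\theta_k(t)-q_k|\le\varphi/N. \tag{2.4}$$

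*Both statements also hold for a reference process on $[t_0,t_0+1]$.*

*Proof.* By (1.2) and the product formula for $\Gamma$,

$$\mathbb Ee^{\pm\lambda\operatorname{Im}H_t(x)}=\prod_{j<N}\prod_{n\ge0}\Big(1+\frac{\lambda^2/4}{(1+j\beta/2+n)^2}\Big)\le e^{C\lambda^2\log N}.$$

Let $\varrho$ be a fixed smooth probability density, rescaled to be supported in $[0,1/N]$. Since $\operatorname{Im}H$ increases at rate at most $N/2$,

$$\Delta\le C+C\max_k|(\varrho*\operatorname{Im}H)(q_k)|.$$

Jensen's inequality gives the moment bound. It also shows that the right side is at most $\varphi/3$ w.o.p. at a fixed time. The right side is a maximum of smooth linear statistics, so §2.2 gives uniformity in time. Finally, $|S_{t_*}|\le C\Delta(\theta(t_*))$, and $S$ is a Brownian motion run for time $O(\log N)$. This proves (2.4).

Now let $\theta',\xi$ be two solutions with the same noise, and let $b\in\mathbb R$. Since $\cot(\cdot/2)$ decreases on $(0,2\pi)$, grouping the drift in pairs shows that $\sum_k(\theta_k'-\xi_k-b)_+^2$ is nonincreasing. Hence $\max_k|\theta_k'-\xi_k|$ is nonincreasing.

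Take for $\xi$ the reference process. Start $\theta'$ at time $t_0$ from an independent C$\beta$E labelled in $[0,2\pi)$. Then

$$\Delta(\xi(t))\le\Delta(\theta'(t))+C\Delta(\theta'(t_0)).$$

Also $\tilde S$ is a Brownian motion started at $0$. Both claims for $\xi$ follow. ∎

### 2.4 Pathwise Gaussian approximation

**Lemma 4.** *W.o.p., for all bounded $t$ and all $w$ with $\varphi/N\le\operatorname{Im}w\le1$,*

$$H_t(w)=G_t(w)+O\Big(\frac{\varphi^2}{N\operatorname{Im}w}\Big).$$

*For a reference process and $t\in[t_0,t_0+1]$, w.o.p. $\tilde H_t(w)$ equals $\tilde G_t(w)-\tilde G_{t_0}(w+i(t-t_0))$ up to the same error.*

*Proof.* Write $K_k=K(w-\theta_k)$. The cotangent addition formula gives

$$(K_k-K_j)\cot\frac{\theta_k-\theta_j}2=2K_jK_k-i(K_j+K_k).$$

We also have $K'=-K^2+iK$. Itô's formula therefore reads

$$dH=\Big[iH'-\frac{(H')^2}N+\Big(\frac2\beta-1\Big)\frac{H''}N\Big]dt-\frac2{\sqrt{\beta N}}\sum_kK_k\,dB_k.$$

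Evaluate this along $w_s=w+i(t-s)$, which removes the term $iH'$. Stop when (2.4) fails.

By (2.1) and (2.3),

$$|H^{(j)}(w)|\le C\varphi\,(\operatorname{Im}w)^{-j},\qquad j=1,2. \tag{2.5}$$

The remaining drift thus integrates to $O(\varphi^2/(N\operatorname{Im}w))$.

The martingale term is

$$-c_\beta\sum_k\int\!\!\int_{I_k}K(w_s-\theta_k(s))\,W(ds\,dy).$$

Replacing $\theta_k(s)$ by $y$ changes it by a martingale with quadratic variation at most

$$C\Big(\frac\varphi N\Big)^2\int_{-\infty}^t(\operatorname{Im}w_s)^{-3}ds\le C\Big(\frac\varphi{N\operatorname{Im}w}\Big)^2.$$

This change is $O(\varphi^2/(N\operatorname{Im}w))$ w.o.p.

It remains to bound the initial terms. Both $H_{t_*}(w_{t_*})$ and $G_{t_*}(w_{t_*})$ are $O(1/N)$ w.o.p. For the reference process, $\tilde H_{t_0}(w_{t_0})=F(Nw_{t_0})=O(e^{-\varphi})$. ∎

## 3. The local coupling

Let $\varphi^{20}\le R\le N^{1/7}$, and define the scales

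$$\delta=\frac{\varphi^3}{NR},\quad\epsilon=\frac{R^{-1/2}}N,\quad\eta=\frac RN,\quad\ell=\frac{R^3}N,\quad\tau=\frac{R^4}N,\quad\rho=\frac{R^6}N.$$

Let $\chi(y)=\epsilon/(|y|+\epsilon)$. For bounded $\alpha\in\mathbb C$ and bounded $b\ge0$, define the regularized observable

$$U_{\alpha,b}(t,x)=\exp\Big(\operatorname{Re}\big(\alpha H_t(x+i\epsilon)\big)+b\sum_k\chi(x-\theta_k(t))\Big).$$

By (2.3), $\sup_x|\log U_{\alpha,b}(t,x)|\le C\Delta\log N$. By Lemma 3, $\sup_xU_{\alpha,b}(t,x)$ is therefore moderate, and so is its analogue for a reference process.

Fix $z=(t,x)$ and the box

$$Q=[t-\tau,t]\times[x-\rho,x+\rho].$$

Let $\tilde W$ equal $W$ on $Q$ and an independent white noise outside $Q$. Let $\xi$ be the reference process driven by $\tilde W$ from time $t_0=t-\tau$. Put

$$Z=Z_\tau(z),\qquad\sigma=\frac{S_{t-\tau}+2\operatorname{Im}Z}N.$$

These variables are $\mathcal F_{t-\tau}$-measurable, and $|\sigma|\le3\varphi/N$ w.o.p. By (2.1), the white noise integral $N\sigma-S_{t_*}$ has integrand

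$$c_\beta P_{t-s}(x-y)\,\mathbf 1_{s<t-\tau}\qquad\text{on }\{s>t_*\}. \tag{3.1}$$

**Proposition 5.** *W.o.p., simultaneously for all $\sigma'$ with $|\sigma'-\sigma|\le\delta$,*

$$U_{\alpha,b}(t,x)=e^{\operatorname{Re}(\alpha Z)}\,\tilde U_{\alpha,b}(t,x-\sigma')\,\big(1+O(R^{-1/4})\big).$$

*Proof.* Put $u_k=\theta_k-\xi_k-\sigma$.

**Step 1: local averages of $u$ are small.** Let $s\in[t-\ell,t]$ and $w=x'+i\eta$ with $|x'-x|\le3\ell$. By Lemma 4, up to an error $O(\varphi^2/R)$, the difference $H_s(w)-\tilde H_s(w)$ is the sum of two terms:

- $G_{t_0}(w+i(s-t_0))$, which by (2.2) differs from $Z$ by a Gaussian variable of variance $O(\ell^2/\tau^2)=O(R^{-2})$;
- an integral against $W-\tilde W$ over $[t_0,s]\times\{|y-x|>\rho\}$, which has variance $O(\tau/\rho)=O(R^{-2})$.

Also, $S_s-\tilde S_s-S_{t_0}$ has variance $O(\tau)=O(R^{-2})$. So w.o.p., for all such $s$ and $w$,

$$H_s(w)-\tilde H_s(w)=Z+O(\varphi^2/R),\qquad S_s-\tilde S_s=S_{t_0}+O(\varphi/R). \tag{3.2}$$

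Expand $F(w-\theta_j)$ to first order around $\theta_j=q_j$. Using (2.1), (2.4) and $\sum_jF(w-q_j)=O(e^{-R})$, we get

$$\sum_j(\theta_j-q_j)P_\eta(x'-q_j)=S_s+2\operatorname{Im}H_s(w)+O(\varphi^2/R).$$

The same identity holds for $\xi$.

Define the probability weights $\omega_j=P_\eta(q_j)/\sum_kP_\eta(q_k)$. Their denominator is $N(1+O(e^{-R}))$. Subtracting the two identities and using (3.2), we find that w.o.p.

$$\Big|\sum_j\omega_{k-j}u_j(s)\Big|\le\frac{C\varphi^2}{NR}\le\frac\delta2\qquad\text{for }s\in[t-\ell,t],\ |q_k-x|\le3\ell. \tag{3.3}$$

**Step 2: each $u_k$ near $x$ is small.** We claim that w.o.p.

$$|u_k(t)|\le2\delta\qquad\text{whenever }|q_k-x|\le\ell/2. \tag{3.4}$$

We prove the upper bound. The lower bound follows by exchanging $\theta$ and $\xi$ and replacing $\sigma$ by $-\sigma$.

Work on $[t-\ell,t]$, up to the first time $t_\dagger$ at which one of the following fails: (2.4) for either process, (3.3), or $|\sigma|\le3\varphi/N$. Set $t_\dagger=\infty$ if none fails, which is the case w.o.p.

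Put $\kappa=\varphi/(N\ell)=\varphi R^{-3}$. Choose a smooth $\psi\ge0$ on $\mathbb T$ such that

- $\psi(y)=0$ for $|y-x|\le\ell$;
- $\psi(y)=5\varphi/N$ for $|y-x|\ge2\ell$;
- $|\psi'|\le C\kappa$ and $|\psi''|\le C\kappa/\ell$.

Set

$$\zeta_k=\xi_k+\sigma+\delta+\psi(\xi_k),\qquad v_k=\theta_k-\zeta_k,\qquad g_k=(v_k)_+,\qquad E=\frac12\sum_{k=1}^Ng_k^2.$$

Since $|u_k|\le5\varphi/N$, we have $v_k<0$ unless $|q_k-x|\le3\ell$. For the $O(N\ell)$ remaining indices, $\theta_k$ and $\xi_k$ are driven by the same Brownian motion.

Itô's formula applies to $v\mapsto v_+^2$, whose derivative is Lipschitz. Write $\mathrm{ct}(r)=\cot(r/2)$, $\psi_k'=\psi'(\xi_k)$ and $\theta_{kj}=\theta_k-\theta_j$, and similarly $\xi_{kj}$ and $\zeta_{kj}$. We obtain

$$dE\le\Big[\frac1N\sum_{\rm pairs}(e_{kj}-D_{kj})+C\kappa\sum_kg_k+C\ell\kappa^2\Big]ds+d\mathcal M,\qquad d\langle\mathcal M\rangle\le\frac{C\kappa^2}NE\,ds. \tag{3.5}$$

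Here the last two terms in the bracket bound the Itô corrections, and

$$\begin{aligned}D_{kj}&=(g_k-g_j)\big(\mathrm{ct}(\zeta_{kj})-\mathrm{ct}(\theta_{kj})\big),\\ e_{kj}&=(g_k-g_j)\big(\mathrm{ct}(\zeta_{kj})-\mathrm{ct}(\xi_{kj})\big)-(g_k\psi_k'-g_j\psi_j')\,\mathrm{ct}(\xi_{kj}).\end{aligned}$$

Each unordered pair modulo $N$ is counted once and is represented with $0<k-j\le N/2$. For almost every time, all three gaps then lie in $(0,3\pi/2]$, and $\zeta_{kj}=\xi_{kj}(1+O(\kappa))$.

On this interval $2/r^2\le-\mathrm{ct}'(r)\le C/r^2$. Since $\theta_{kj}-\zeta_{kj}=v_k-v_j$,

$$D_{kj}\ge\frac{2(g_k-g_j)(v_k-v_j)}{\theta_{kj}\,\zeta_{kj}}\ge0. \tag{3.6}$$

*Pairs with $k-j>\varphi$.* Here $\xi_{kj}\ge(k-j)/N$, so $|e_{kj}|\le C\kappa N(g_k+g_j)/(k-j)$. These pairs contribute at most $C\kappa\log N\sum_kg_k$ to $N^{-1}\sum e_{kj}$.

*Pairs with $k-j\le\varphi$.* These gaps may be arbitrarily small. Put $y=|g_k-g_j|/\zeta_{kj}$. From

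$$g_k\psi_k'-g_j\psi_j'=(g_k-g_j)\psi_k'+g_j(\psi_k'-\psi_j')$$

we get $|e_{kj}|\le C\kappa y+C\kappa g_j/\ell$.

We have $\theta_{kj}\le\zeta_{kj}+|v_k-v_j|$ and $|v_k-v_j|\ge|g_k-g_j|$. So (3.6) gives $D_{kj}\ge2y^2/(1+y)$. Since $\kappa\to0$, we have $C\kappa y-y^2/(1+y)\le C'\kappa^2$ for all $y\ge0$. Therefore

$$|e_{kj}|\le\tfrac12D_{kj}+C\kappa^2\,\mathbf 1_{g_k+g_j>0}+C\kappa g_j/\ell.$$

Only $O(N\ell\varphi)$ of these pairs have $g_k+g_j>0$. The last two terms thus contribute at most $C\varphi\ell\kappa^2+C\kappa\sum_kg_k$ to $N^{-1}\sum e_{kj}$.

*The remaining half of the dissipation.* We have $\theta_{kj},\zeta_{kj}\le C(q_{k-j}+\eta)$, and so $(\theta_{kj}\zeta_{kj})^{-1}\ge cN\omega_{k-j}/\eta$. If $g_k>0$, then (3.3) and $\psi\ge0$ give $\sum_j\omega_{k-j}v_j\le-\delta/2$. By (3.6),

$$\frac1{2N}\sum_{\rm pairs}D_{kj}\ge\frac c\eta\sum_kg_k\Big(v_k-\sum_j\omega_{k-j}v_j\Big)\ge\frac c\eta\Big(2E+\frac\delta2\sum_kg_k\Big).$$

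Now $\delta/\eta=\varphi^3R^{-2}\gg\kappa\log N$, so all terms linear in $g$ are absorbed. Thus (3.5) becomes

$$dE\le\Big(-\frac c\eta E+C\varphi\ell\kappa^2\Big)ds+d\mathcal M.$$

Take $p=\varphi^2$, so that $p/N\le\varphi\ell$. Take

$$E_*=C\varphi\eta\ell\kappa^2=\frac{C\varphi^3}{(NR)^2}$$

with $C$ large. By Itô's formula, the drift of $E^p$ is at most

$$\frac{cp}\eta E^{p-1}(E_*-E)\le\frac{cp}\eta\Big((2E_*)^p-\frac12E^p\Big).$$

We have $E\le1$ before $t_\dagger$, and $\ell/\eta=R^2\gg\log N$. Integrating with the factor $e^{cps/2\eta}$ gives

$$\mathbb E\big[E(t)^p;\,t_\dagger>t\big]\le e^{-cpR^2/2}+2(2E_*)^p\le3(2E_*)^p.$$

Since $E_*/\delta^2=O(\varphi^{-3})$, Markov's inequality shows that $E(t)\le\delta^2/2$ w.o.p. In that case $v_k(t)\le\delta$ for all $k$. For $|q_k-x|\le\ell/2$ we have $\psi(\xi_k)=0$, and (3.4) follows.

**Step 3: comparison of the observables.** At time $t$, put

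$$\Sigma(r)=\sum_k|\theta_k-\xi_k-\sigma'|\,\max_y\,(|y-x|+r)^{-2},$$

where $y$ ranges between $\theta_k$ and $\xi_k+\sigma'$. Split the sum at $|q_k-x|=20\varphi/N$ and at $|q_k-x|=\ell/2$. By (2.4) and (3.4),

$$\Sigma(r)\le C\big(\varphi\delta r^{-2}+N\delta r^{-1}+\varphi/\ell\big).$$

Consequently

$$\epsilon\,\Sigma(\epsilon)+\int_\epsilon^\eta\Sigma(r)\,dr\le C\varphi^4R^{-1/2}\le CR^{-1/4}.$$

Consider $H_t(x+ir)-\tilde H_t(x-\sigma'+ir)$. At $r=\eta$ it equals $Z+O(\varphi^2/R)$, by (3.2) and (2.5). Its derivative in $r$ is $O(\Sigma(r))$, by (2.1). At $r=\epsilon$ it therefore equals $Z+O(R^{-1/4})$.

Finally, $|\chi'(y)|=\epsilon(|y|+\epsilon)^{-2}$, so the two sums involving $\chi$ differ by at most $\epsilon\Sigma(\epsilon)$. ∎

## 4. Removing the regularization

**Lemma 6.** *Let $\nu=\operatorname{Re}\alpha>-1$ and $a=\min(1,1+\nu)$. If $R^a\ge\varphi^{20}$, then*

$$\mathbb E\,|U_{\alpha,b}(z)-V_\alpha(z)|\le CR^{-a/8}M_N(\alpha).$$

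*The constant is locally uniform in $\alpha$ and $b$.*

*Proof.* Take $x=0$ and use unordered C$\beta$E angles in $(-\pi,\pi]$. Write $V=\prod_k\mathsf w(\theta_k)$ and $U=\prod_k\mathsf w_\epsilon(\theta_k)$. Then

$$\mathsf w(y)\asymp|y|^\nu,\qquad\mathsf w_\epsilon(y)\asymp(|y|+\epsilon)^\nu,\qquad\Big|\log\frac{\mathsf w_\epsilon(y)}{\mathsf w(y)}\Big|\le\frac{C\epsilon}{|y|}.$$

Moreover, $\log\mathsf w(y)-\nu\log|y|$ is Lipschitz on each side of $0$.

We may discard the event $\{\Delta>\varphi\}$ by Hölder's inequality. Indeed, $U$ is moderate, $\|V\|_{L^p}\le N^C$ for some $p>1$ by (1.2), and $M_N(\alpha)\ge1$ by Jensen's inequality.

On $\{\Delta\le\varphi\}$, an arc of length $O(1/N)$ contains $O(\varphi)$ particles. On this event, (2.3) applied to $1/\max(|y|,s)$ also gives

$$\sum_{|\theta_k|>s}|\theta_k|^{-1}\le C\varphi/s\qquad(\epsilon\le s\le2/N). \tag{4.1}$$

Let $r=R^{-1/4}/N$, and let $n$ be the number of particles in $[-r,r]$. By (4.1), the particles outside $[-r,r]$ contribute the same factor to $U$ and to $V$, up to $1+O(\varphi R^{-1/4})$. This handles the case $n=0$. It remains to bound the expectation of $\max(U,V)$ on

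$$\mathcal E=\{\Delta\le\varphi,\ n\ge1\}.$$

We do so by pushing the particles away from $0$. Let $g$ be the piecewise affine function on $[0,1]$ whose graph has vertices

$$(0,\varphi^{-2}),\qquad(R^{-a/4},2\varphi^{-2}),\qquad(1,1).$$

Its first slope is $\Lambda=\varphi^{-2}R^{a/4}\ge R^{a/8}$. Its second slope is at least $1-2\varphi^{-2}$.

Define an odd increasing map $T$ by

$$(NT(y))^a=g\big((Ny)^a\big)\quad(0<y<1/N),\qquad T(y)=y\quad(y\ge1/N).$$

For $0<|y|<1/N$, with $g'$ evaluated at $|Ny|^a$,

$$|T(y)|\ge|y|,\qquad|T(y)-y|\le\frac C{\varphi^2N},\qquad T'(y)=g'\cdot\Big|\frac{T(y)}y\Big|^{1-a}\ge1-2\varphi^{-2}.$$

Apply $T$ to every particle of a configuration in $\mathcal E$.

*The C$\beta$E density decreases by at most a constant factor.* There are $O(\varphi^2)$ pairs inside $[-2/N,2/N]$, and each of their chords is multiplied by at least $1-2\varphi^{-2}$. For all other pairs, (4.1) bounds the total change of the logarithms of the chords by

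$$C\varphi\cdot(\varphi^2N)^{-1}\cdot\varphi N=C.$$

*The weights and the Jacobian gain a factor of order $\Lambda$ for each particle in $[-r,r]$.* Since $\nu+1-a\ge0$, we have $|T(y)|^\nu T'(y)\ge|y|^\nu g'$. Hence

$$\begin{aligned}\mathsf w(T(y))T'(y)&\ge(1-C\varphi^{-2})\,\mathsf w(y)&&(r<|y|<1/N),\\ \mathsf w(T(y))T'(y)&\ge c\Lambda\max(\mathsf w(y),\mathsf w_\epsilon(y))&&(0<|y|<r).\end{aligned}$$

When $\nu>0$, the second line uses $T'=\Lambda$ and $|T(y)|\ge(\varphi^2N)^{-1}\ge r+\epsilon$.

Altogether, on $\mathcal E$,

$$V(T\theta)\prod_kT'(\theta_k)\ge c(c\Lambda)^n\max(U,V)(\theta)\ge c'\Lambda\max(U,V)(\theta).$$

Since $T$ is injective, a change of variables gives $\mathbb E[\max(U,V);\mathcal E]\le C\Lambda^{-1}\mathbb EV$. ∎

## 5. Proof of Theorem 2

### 5.1 Averaging out the rotation

Put

$$\Phi_{\alpha,b}(y)=\mathbb E\,\tilde U_{\alpha,b}(t,y).$$

The law of the reference configuration is invariant under rotation by $2\pi/N$. Hence $\Phi_{\alpha,b}$ is $2\pi/N$-periodic. Let $\bar\Phi_{\alpha,b}$ be its mean. We will not need to compute it.

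**Lemma 7.** *Let $(X,\mathbf y)\in\mathbb R\times\mathbb R^m$ be Gaussian, with $\operatorname{Cov}(\mathbf y)\ge\lambda I$ and $\lambda\ge1$. Let $\Psi\ge0$ be $2\pi$-periodic in each variable, with mean $\bar\Psi$. Then*

$$\mathbb E[e^X\Psi(\mathbf y)]=\bar\Psi\,\mathbb E[e^X]\,\big(1+O_m(e^{-\lambda/2})\big).$$

*Proof.* Tilting by $e^X$ changes only the mean of $\mathbf y$. Under the tilted law, the Fourier coefficient of $\mathbf y$ modulo $2\pi$ at $\mathbf n\in\mathbb Z^m$ has modulus at most $e^{-\lambda|\mathbf n|^2/2}$. Its density with respect to the uniform law is therefore $1+O_m(e^{-\lambda/2})$. ∎

Consider the region

$$\mathcal D(z)=\{(s,y):\ \tau<t-s<\rho,\ |y-x|\le t-s\}.$$

On it, the integrand (3.1) satisfies

$$\int_{\mathcal D(z)}c_\beta^2P_{t-s}(x-y)^2\,ds\,dy\ge c\log R. \tag{5.1}$$

Define

$$\Gamma_\alpha(z)=\frac{e^{\operatorname{Re}(\alpha Z_\rho(z))}}{\mathbb Ee^{\operatorname{Re}(\alpha Z_\rho(z))}}.$$

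**Lemma 8.** *There is $c=c(\beta)>0$ such that $U=U_{\alpha,b}(z)$ satisfies*

$$\mathbb EU=\bar\Phi_{\alpha,b}\,\mathbb E\big[e^{\operatorname{Re}(\alpha Z)}\big]\,(1+O(R^{-c})), \tag{5.2}$$

$$\mathbb E[U\mid\mathcal F_{t-\rho}]=\mathbb E[U]\,\Gamma_\alpha(z)\,(1+O(R^{-c}))+\text{negligible}. \tag{5.3}$$

*Proof.* The process $\xi$ is independent of $\mathcal F_{t-\tau}$. Proposition 5 with $\sigma'=\sigma$ therefore gives

$$\mathbb E[U\mid\mathcal F_{t-\tau}]=e^{\operatorname{Re}(\alpha Z)}\,\Phi_{\alpha,b}(x-\sigma)\,(1+O(R^{-1/4}))+\text{negligible}.$$

Given $\mathcal F_{t-\rho}$, the pair $(Z,N\sigma)$ is Gaussian, and $N\sigma$ has variance at least $c\log R$ by (5.1). Lemma 7 gives

$$\mathbb E[U\mid\mathcal F_{t-\rho}]=\bar\Phi_{\alpha,b}\,\mathbb E\big[e^{\operatorname{Re}(\alpha Z)}\big]\,\Gamma_\alpha(z)\,(1+O(R^{-c}))+\text{negligible}.$$

Take expectations. Since $\mathbb EU\ge1$ by Jensen's inequality, we obtain (5.2), and then (5.3). ∎

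### 5.2 Several singularities

Take $R=(Nd)^{1/7}$. Then $\varphi^{20}\le R\le N^{1/7}$ and $d=R\rho$.

Apply the construction of §3 at each $z_j$, with independent auxiliary noises. Denote the resulting objects by $Q_j,\xi^j,Z^j,\sigma_j$. The boxes $Q_j$ are disjoint. The processes $\xi^j$ are therefore mutually independent, and they are independent of

$$\mathcal G=\sigma\big(\theta(t_*),\ W\text{ outside }\textstyle\bigcup_jQ_j\big).$$

*The smooth statistics.* Let $P_\eta f$ be the Poisson smoothing of $f$. Then

$$\|f_j'-P_\eta f_j'\|_{L^1}\le C\eta\log N\,\|f_j''\|_{L^1}.$$

By (2.3) and Lemma 4, w.o.p.

$$L_{s_j}(f_j)=Y_j+O(\varphi^3/R),\qquad Y_j:=\frac1\pi\int f_j'(y)\operatorname{Im}G_{s_j}(y+i\eta)\,dy.$$

Both $e^{L_{s_j}(f_j)}$ and $e^{Y_j}$ are moderate. As a white noise integral, $Y_j$ has integrand

$$c_\beta(P_{\eta+s_j-s}f_j')(y)\,\mathbf 1_{s<s_j}.$$

This is $O(\varphi/d)$, because $\|f_j'\|_\infty\le\|f_j''\|_{L^1}$.

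*Deleting the noise in the boxes.* Put

$$X=\sum_j\big(\operatorname{Re}(\alpha_jZ^j)+Y_j\big).$$

Let $X^\circ$ and $\sigma_j^\circ$ be obtained from $X$ and $\sigma_j$ by deleting the part of the white noise integral over $\bigcup_kQ_k$. They are $\mathcal G$-measurable.

The integrands of $Z^j$ and $N\sigma_j$ vanish on $Q_j$ and are $O(1/d)$ on the other boxes. The boxes have area $O(\tau\rho)$, and $\tau\rho/d^2=R^{-4}$. Hence

$$\operatorname{Var}X-\operatorname{Var}X^\circ=\operatorname{Var}(X-X^\circ)=O(\varphi^2R^{-4}).$$

Moreover, w.o.p. $|X-X^\circ|\le C\varphi^2R^{-2}$ and $|\sigma_j-\sigma_j^\circ|\le\delta$.

*Factorization.* Let

$$\mathcal I_b=\mathbb E\prod_jU_{\alpha_j,b}(z_j)\,e^{L_{s_j}(f_j)}.$$

Jensen's inequality gives $\mathcal I_b\ge1$, so negligible terms can be absorbed into relative errors. Apply Proposition 5 with $\sigma'=\sigma_j^\circ$ and condition on $\mathcal G$. This gives

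$$\mathcal I_b=\mathbb E\Big[e^{X^\circ}\prod_j\Phi_{\alpha_j,b}(x_j-\sigma_j^\circ)\Big](1+O(R^{-1/4})).$$

The regions $\mathcal D(z_j)$ are disjoint from each other and from the boxes. On $\mathcal D(z_j)$, the integrand of $N\sigma_j^\circ$ obeys (5.1). For $k\ne j$, the integrand of $N\sigma_k^\circ$ has squared norm $O(\rho^2/d^2)=O(R^{-2})$ there.

It follows that, given $\theta(t_*)$, the Gaussian vector $(N\sigma_j^\circ)_j$ has covariance at least $(c\log R)I$. Lemma 7 and (5.2) now yield

$$\mathcal I_b=\exp\Big(\frac12\operatorname{Var}X-\frac12\sum_j\operatorname{Var}\operatorname{Re}(\alpha_jZ^j)\Big)\prod_j\mathbb EU_{\alpha_j,b}\;(1+O(R^{-c})). \tag{5.4}$$

*The Gaussian factor.* By (2.2), $\mathbb EZ^jZ^k=0$ and

$$\begin{aligned}\mathbb EZ^j\overline{Z^k}&=-\frac2\beta F\big(x_j-x_k+i|t_j-t_k|+2i\tau\big),\\ \mathbb EZ^jY_k&=-\frac2\beta\sum_{n\ge1}\hat f_k(n)\,e^{inx_j-n(|t_j-\tau-s_k|+\tau+\eta)},\\ \mathbb EY_jY_k&=\frac2\beta\sum_n|n|\hat f_j(n)\hat f_k(-n)\,e^{-|n|(|s_j-s_k|+2\eta)}.\end{aligned}$$

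We have $|\hat f_j(n)|\le C\log N\,\min(|n|^{-1},d^{-1}n^{-2})$. Setting $\tau=\eta=0$ in these expressions, with $j\ne k$ in the first, thus changes them by $O(\varphi\tau/d)=O(\varphi R^{-3})$. So the exponent in (5.4) is $\mathcal Q+O(R^{-1})$.

Lemma 6 with $a=1$ now gives, for every fixed $b\ge0$,

$$\mathcal I_b=e^{\mathcal Q}\prod_jM_N(\alpha_j)\,(1+O(R^{-c})). \tag{5.5}$$

*Conclusion.* When $\operatorname{Re}\alpha\ge0$, the one-particle factors of $V_\alpha$ and $U_{\alpha,0}$ satisfy $|\mathsf w/\mathsf w_\epsilon-1|\le b\chi$ for some $b=b(A)$. Indeed, the ratio is bounded on $|y|\le\epsilon$, and its logarithm is $O(\epsilon/|y|)$ elsewhere.

The elementary inequality $|\prod_k(1+a_k)-1|\le e^{\sum_k|a_k|}-1$ then gives

$$\Big|\prod_jV_{\alpha_j}(z_j)-\prod_jU_{\alpha_j,0}(z_j)\Big|\le\prod_jU_{\alpha_j,b}(z_j)-\prod_jU_{\alpha_j,0}(z_j).$$

The expectation in Theorem 2 therefore differs from $\mathcal I_0$ by at most $\mathcal I_b-\mathcal I_0$. By (5.5), Theorem 2 follows. ∎

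## 6. Proof of Theorem 1

We may assume $f\ge0$. Fix $p\in(1,2]$ with $p\operatorname{Re}\alpha>-1$.

Choose $R\in[\varphi^{A_0},2\varphi^{A_0}]$, where $A_0$ is a large constant. We take $A_0$ so large that Lemma 6 applies to both $\alpha$ and $p\alpha$, and that every error $O(R^{-c})$ below is $O(1/\log N)$. Within this range we can arrange that

$$J:=-\log(1-e^{-2\rho})$$

is an integer. Note that $J\sim\log N$ and $\log R\asymp\log\log N$.

Write $\Gamma=\Gamma_\alpha$. Steps 1–3 show that

$$c_N\int f\Big(\frac{V_\alpha}{M_N(\alpha)}-\Gamma\Big)dz\longrightarrow0\quad\text{in probability.} \tag{6.1}$$

Step 4 identifies the limit of $c_N\Gamma\,dz$.

**Step 1: truncation.** Let $\hat U=U_{\alpha,0}/\mathbb EU_{\alpha,0}$. By Lemma 6,

$$\mathbb E\big|\hat U-V_\alpha/M_N(\alpha)\big|=O(R^{-c}).$$

We have $U_{\alpha,0}^p=U_{p\alpha,0}$ and $\Gamma_{p\alpha}\Gamma^{1-p}=e^{-p(p-1)\gamma^2J/2}\,\Gamma$. Apply (5.3) and Lemma 6 to $p\alpha$, and use (1.2). This gives

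$$\mathbb E\big[\hat U^p\Gamma^{1-p}\big]\le C(N\rho)^{p(p-1)\gamma^2/2}\le CR^{24(p-1)}.$$

Let $U^\flat=\min(\hat U,R^{25}\Gamma)$. Then

$$\mathbb E(\hat U-U^\flat)\le R^{-25(p-1)}\,\mathbb E\big[\hat U^p\Gamma^{1-p}\big]\le CR^{1-p}.$$

Using a jointly measurable version of the conditional expectation, define

$$\Xi(z)=U^\flat(z)-\mathbb E[U^\flat(z)\mid\mathcal F_{t-\rho}].$$

By (5.3),

$$\mathbb E\Big|\frac{V_\alpha}{M_N(\alpha)}-\Gamma-\Xi\Big|=O(1/\log N),$$

and

$$|\Xi|\le R^{25}\Gamma,\qquad\mathbb E\big[|\Xi|\,\big|\,\mathcal F_{t-\rho}\big]\le3\Gamma+\text{negligible}. \tag{6.2}$$

To prove (6.1), it suffices to show that $c_N\int f\,\Xi\to0$ in probability.

**Step 2: barriers.** For $1\le j\le J$, define $r_j\asymp e^{-j}$ by $-\log(1-e^{-2r_j})=j$. Thus $r_J=\rho$. Put

$$h_j(z)=\gamma^{-1}\operatorname{Re}\big(\alpha Z_{r_j}(z)\big).$$

For fixed $z$, the increments in $j$ use disjoint parts of the noise. By (2.2), $(h_j(z))_j$ is therefore a standard Gaussian random walk. Moreover, $\Gamma=e^{\gamma h_J-\gamma^2J/2}$.

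Let

$$b_j=\begin{cases}\log R,&j<J-54\log R,\\-26\log R,&j\ge J-54\log R.\end{cases}$$

Define two $\mathcal F_{t-\rho}$-measurable events:

$$\mathcal A_0(z)=\{h_j(z)\le2j+\log R\ \ \forall j\le J\},\qquad\mathcal A(z)=\{h_j(z)\le2j+b_j\ \ \forall j\le J\}.$$

By (2.2), $\mathbb E(h_j(z)-h_j(z'))^2\le C|z-z'|/r_j$. Dudley's bound and the Borell–TIS inequality show that, on a box of side $r_j$,

$$\mathbb P\big(\sup h_j>2j+\log R\big)\le e^{-(2j+\log R-C)^2/2j}\le Ce^{-2j}R^{-2}.$$

The support of $f$ is covered by $O(e^{2j})$ such boxes. So $\mathcal A_0(z)$ holds for all $z\in\operatorname{supp}f$ with probability $1-O(JR^{-2})=1-o(1)$.

Next, $\mathbb E[\Gamma\mathbf 1_{\mathcal A_0\setminus\mathcal A}]$ is the probability of $\mathcal A_0\setminus\mathcal A$ for a Gaussian walk with drift $\gamma$. If $\gamma<2$, this is $O(e^{-cJ})$.

If $\gamma=2$, the centered walk $h_j-2j$ must do two things:

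- It must stay below $\log R$ up to time $J/2$. By the standard ballot estimate, this has probability $O(\log R/\sqrt J)$.
- At one of the last $O(\log R)$ times, it must lie in $(-26\log R,\log R]$. Given the first half of the walk, this has probability $O(\log R/\sqrt J)$ for each such time.

In both cases,

$$c_N\,\mathbb E[\Gamma\mathbf 1_{\mathcal A_0\setminus\mathcal A}]=O\big((\log R)^3/\sqrt J\big)\longrightarrow0.$$

By the second bound in (6.2), we conclude that $c_N\int f\,\Xi\,\mathbf 1_{\mathcal A^c}\to0$ in probability.

**Step 3: orthogonality in time.** The variable $\Xi(z)\mathbf 1_{\mathcal A(z)}$ is $\mathcal F_t$-measurable and is centered given $\mathcal F_{t-\rho}$. Two such variables are orthogonal when $|t-t'|>\rho$. By (6.2),

$$\mathbb E\Big(\int f\,\Xi\,\mathbf 1_{\mathcal A}\Big)^2\le R^{50}\iint_{|t-t'|\le\rho}f(z)f(z')\,\mathbb E\big[\Gamma(z)\Gamma(z')\mathbf 1_{\mathcal A(z)}\big]\,dz\,dz'. \tag{6.3}$$

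For a pair in this strip, choose $j\le J$ with $r_j\asymp|x-x'|+\rho$. The pairs assigned to a given $j$ have measure $O(e^{-J-j})$. By (2.2),

$$\mathbb Eh_J(z)h_J(z')=j+O(1),\qquad\mathbb Eh_j(z)h_J(z')=j+O(1).$$

Put $\lambda=2(\gamma-1)_+$ and use $\mathbf 1_{\mathcal A(z)}\le e^{\lambda(2j+b_j-h_j(z))}$. A Gaussian computation gives

$$\mathbb E\big[\Gamma(z)\Gamma(z')\mathbf 1_{\mathcal A(z)}\big]\le C\exp\Big(\big(\gamma^2-2(\gamma-1)_+^2\big)j+\lambda b_j\Big).$$

If $\gamma<2$, the coefficient of $j$ is less than $2$, so (6.3) is $O(N^{-c})$.

If $\gamma=2$, then (6.3) is at most

$$CR^{50}\sum_{j\le J}e^{j-J+2b_j}\le CR^{-2}.$$

In both cases (6.3) is $o(c_N^{-2})$. This proves (6.1).

**Step 4: the Gaussian limit.** The covariance of $h_J$ is

$$-\log\big|1-e^{-|t-t'|-2\rho+i(x-x')}\big|.$$

On compact sets, both this covariance and that of the mollified field $h^{(\rho)}$ equal $-\log(|z-z'|+\rho)+O(1)$. Both converge to (1.3) uniformly away from the diagonal. Also $\log(1/\rho)\sim\log N$.

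Apply (G1) and (G2) with reference measures $c_Nf\,dz$. They show that

$$\mathfrak m_N:=c_Nf\,\Gamma\,dz\quad\text{converges in law to}\quad\mathfrak m:=f\mu_\gamma.$$

We now upgrade this to convergence in probability. Let $\psi\in C_c^\infty(\mathcal C)$ be real. The functions $k_N(z)=\mathbb E[h_J(z)W(\psi)]$ converge locally uniformly to the continuous function $k(z)=\mathbb E[h(z)W(\psi)]$. For $s>0$, the Cameron–Martin formula gives

$$\mathbb E\Big[e^{W(\psi)-\frac12\|\psi\|_2^2}\,e^{-s\mathfrak m_N(1)}\Big]=\mathbb Ee^{-s\mathfrak m_N(e^{\gamma k_N})}\longrightarrow\mathbb Ee^{-s\mathfrak m(e^{\gamma k})}.$$

The same computation applies to the mollified measures, which converge in probability. It identifies this limit as

$$\mathbb E\Big[e^{W(\psi)-\frac12\|\psi\|_2^2}\,e^{-s\mathfrak m(1)}\Big].$$

The variables $e^{W(\psi)}$ span a dense subspace of $L^2(\sigma(W))$. Hence $e^{-s\mathfrak m_N(1)}\to e^{-s\mathfrak m(1)}$ weakly in $L^2$. The case $s=2$ gives convergence of the norms for $s=1$, so for $s=1$ the convergence is strong.

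Therefore $c_N\int f\,\Gamma\,dz\to\int f\,d\mu_\gamma$ in probability. Together with (6.1), this proves Theorem 1. ∎
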